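\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{propo}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rmq}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1:} }{\hfill$\Box$\medskip}

\def\Om{\Omega}
\def\om{\omega}
\newcommand{\yv}{\mathbf{y}}\newcommand{\zv}{\mathbf{z}}\newcommand{\vv}{\mathbf{v}}
\newcommand{\uv}{\mathbf{u}}\newcommand{\wv}{\mathbf{w}}\newcommand{\ev}{\mathbf{e}}
\newcommand{\bv}{\mathbf{b}}\newcommand{\cv}{\mathbf{c}}\newcommand{\gv}{\mathbf{g}}
\newcommand{\nv}{\mathbf{n}}\newcommand{\xv}{\mathbf{x}}\newcommand{\ov}{\mathbf{0}}
\newcommand{\Hv}{\mathbf{H}}\newcommand{\Vv}{\mathbf{V}}\newcommand{\Lv}{\mathbf{L}}
\newcommand{\Av}{\mathbf{A}}\newcommand{\Pv}{\mathbf{P}}\newcommand{\Uv}{\mathbf{U}}
\newcommand{\Bv}{\mathbf{B}}\newcommand{\Wv}{\mathbf{W}}\newcommand{\Fv}{\mathbf{F}}
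\newcommand{\Sv}{\mathbf{S}}\newcommand{\Yv}{\mathbf{Y}}
\newcommand{\xiv}{\boldsymbol{\xi}}\newcommand{\sv}{\boldsymbol{\sigma}}
\newcommand{\ph}{\boldsymbol{\varphi}}
\newcommand{\E}{\mathcal{E}}\newcommand{\TT}{\mathcal{T}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title{\textbf{Global null control of the Leray-$\alpha$ and Navier-Stokes systems at polynomial cost}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cost of bringing a viscous incompressible fluid to rest. The fluid fills a smooth bounded domain in dimension two or three, satisfies Navier slip-with-friction conditions and is controlled on an arbitrarily small open set. We prove that every state of finite energy can be driven exactly to zero at time $T$ by a control whose norm is polynomial in $1/T$, in the inverse of the viscosity and in the size of the state. For the Stokes system, the same task has exponential cost as soon as there is vorticity outside the control region. The estimate is first obtained for the Leray-$\alpha$ model, uniformly for small $\alpha$, and then passes to the Navier-Stokes system. We also discuss boundary controls and the no-slip condition, for which the corresponding estimate remains open.
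\end{abstract}

\section{Introduction. The main results}

Throughout, $\Om\subset\mathbb{R}^N$ ($N=2$ or $3$) is a bounded domain with $C^\infty$ boundary $\Gamma$ and outward unit normal $\nv$, and $\om\subset\Om$ is any nonempty open set. Given $T>0$, we write $Q=\Om\times(0,T)$ and $\Sigma=\Gamma\times(0,T)$. We fix a smooth field $M$ of symmetric nonnegative matrices on $\Gamma$, which describes the friction at the wall, and we put
\[
D(\yv)=\tfrac12(\nabla\yv+\nabla\yv^T),\qquad \mathcal{N}(\yv)=[\,2D(\yv)\nv+M\yv\,]_{\rm tan}.
\]

The controlled Navier-Stokes system with viscosity $\nu$ and Navier boundary conditions is
\begin{equation}\label{NS}
\left\{\begin{array}{lll}
\yv_t-\nu\Delta\yv+(\yv\cdot\nabla)\yv+\nabla p=\vv1_\om,\quad \nabla\cdot\yv=0 &\hbox{in}&Q,\\
\yv\cdot\nv=0,\quad \mathcal{N}(\yv)=\ov &\hbox{on}&\Sigma,\\
\yv(0)=\yv_0 &\hbox{in}&\Om.
\end{array}\right.
\end{equation}
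Its Leray-$\alpha$ regularization, written for $\nu=1$, is
\begin{equation}\label{LA}
\left\{\begin{array}{lll}
\yv_t-\Delta\yv+(\zv\cdot\nabla)\yv+\nabla p=\vv1_\om,\quad \nabla\cdot\yv=0 &\hbox{in}&Q,\\
\zv-\alpha^2\Delta\zv+\nabla\pi=\yv,\quad \nabla\cdot\zv=0 &\hbox{in}&Q,\\
\yv\cdot\nv=\zv\cdot\nv=0,\quad \mathcal{N}(\yv)=\mathcal{N}(\zv)=\ov &\hbox{on}&\Sigma,\\
\yv(0)=\yv_0 &\hbox{in}&\Om.
\end{array}\right.
\end{equation}

The scalar product and norm of $L^2$ are denoted by $(\cdot\,,\cdot)$ and $\|\cdot\|$, and the norm of $\Hv^k(\Om)$ by $\|\cdot\|_k$. Unless otherwise stated, the constants $C,c,C_0,c_0,\dots$ are positive and depend only on $\Om$, $\om$ and $M$. We use the spaces
\[
\Hv=\{\uv\in\Lv^2(\Om):\nabla\cdot\uv=0\hbox{ in }\Om,\ \uv\cdot\nv=0\hbox{ on }\Gamma\},\qquad \Vv=\Hv\cap\Hv^1(\Om).
\]

The problem addressed in this paper is the following:
\begin{quote}\it
Given $\yv_0\in\Hv$, find a control $\vv$ and an associated state such that
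\begin{equation}\label{null}
\yv(T)=\ov\quad\hbox{in }\Om,
\end{equation}
and estimate $\vv$ when $T$ or $\nu$ is small and when $\yv_0$ is large.
\end{quote}

Questions of this type go back to J.-L.~Lions, who also asked whether turbulence could make a fluid easier to control \cite{Lions}. For the Leray-$\alpha$ system with Dirichlet conditions, Araruna, Fern\'andez-Cara and Souza \cite{AFS} proved local null controllability with controls bounded independently of $\alpha$. Their open questions include large data and Navier conditions.

The existence of null controls for the Navier-Stokes system is now well understood. With Navier conditions, Coron \cite{Coron} obtained a global approximate result in the plane and Guerrero \cite{Guerrero} a local exact result. Coron, Marbach and Sueur \cite{CMS} proved small-time global exact controllability when the control meets every component of $\Gamma$; see \cite{LSZ} for smooth solutions and \cite{CF} for surfaces without boundary. The no-slip problem, with an arbitrary control region, has just been solved by Huang, Liu and Zhuo \cite{HLZ} and by Liao, L\"u, Wang and Zhang \cite{LLWZ}.

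Much less is known about the size of the controls. For the Stokes system with Dirichlet conditions and $\nu=1$, the cost is of order $e^{C/T}$ \cite{CSL}. A transport term can lower the cost of a linear parabolic equation \cite{CG,BP}, and the viscous Burgers equation can be controlled to nonzero constants at a cost independent of the viscosity \cite{GG}. The global results quoted above end with a local argument, which is only available in an exponentially small ball. To our knowledge, no subexponential bound has been proved for a Navier-Stokes fluid with uncontrolled walls.

Our first result concerns the regularized system.

\begin{thm}\label{T1}
There exists $m>0$, depending only on $\Om$, $\om$ and $M$, with the following property. Let $T\in(0,1]$ and $\yv_0\in\Hv$, and set $\rho=(2+\|\yv_0\|)/T$. For every $\alpha\in(0,\rho^{-m}]$, there exists a control $\vv_\alpha$ such that the solution to \eqref{LA} satisfies \eqref{null} and
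\begin{equation}\label{costa}
\|\vv_\alpha\|_{L^\infty(0,T;\Lv^2(\om))}\le\rho^m .
\end{equation}
\end{thm}

Letting $\alpha\to0^+$, we obtain our main result.

\begin{thm}\label{T2}
Let $m$ be as in Theorem \ref{T1}. For all $\nu,T\in(0,1]$ and all $\yv_0\in\Hv$, there exist a control $\vv$ and a Leray-Hopf solution to \eqref{NS} satisfying \eqref{null}, with
\begin{equation}\label{cost}
\|\vv\|_{L^\infty(0,T;\Lv^2(\om))}\le\left(\frac{2+\|\yv_0\|}{\nu^2\,T}\right)^m .
\end{equation}
When $\nu=1$, $\vv$ is the weak-$*$ limit of a subsequence of the controls $\vv_\alpha$.
\end{thm}

Thus, the cost grows at most like a power of the Reynolds number, and no geometric condition is imposed on $\om$. The next result shows that \eqref{cost} is a nonlinear effect and that polynomial growth in $1/T$ cannot be avoided.

\begin{thm}\label{T3}
Let $\nu=1$ and let $\yv_0\in\Hv$ be such that $\curl\yv_0\not\equiv\ov$ in $\Om\setminus\overline\om$. There exists $c>0$, depending also on $\yv_0$, such that for all small $T$:
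\begin{itemize}
\item[a)] Every null control for the Stokes system, i.e. for \eqref{NS} without the term $(\yv\cdot\nabla)\yv$, satisfies $\|\vv\|_{L^\infty(\Lv^2)}\ge e^{c/T}$.
\item[b)] Every null control for a Leray-Hopf solution to \eqref{NS} satisfies $\|\vv\|_{L^\infty(\Lv^2)}\ge c\,T^{-3/2}$.
\end{itemize}
\end{thm}

The proof of Theorem \ref{T1} has to overcome two difficulties:
\begin{itemize}
\item The return method gives only polynomial accuracy at polynomial cost, whereas the local result needs exponential accuracy. We bridge the gap by aiming at a whole finite-dimensional ball of targets. A degree argument then shows that one of the states actually reached decays extremely fast with no control at all. The ingredients come from exact controllability in projections \cite{AS,Shi} and from the cone property for inertial manifolds \cite{FST}. The argument needs continuous dependence on the control, and this is why we work with \eqref{LA}.
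\item To act at distance $\varepsilon$ from the wall, we must deform the fluid by a power of $1/\varepsilon$. The boundary layer is deformed as well, and the usual energy estimate then loses an exponential factor. We avoid this loss by running a steady flow forwards and backwards, with a speed inversely proportional to the distance in time from the turning point.
\end{itemize}

Section \ref{S2} contains the spectral tools, the local result and the degree argument. Section \ref{S3} is devoted to approximate control at polynomial cost. The three theorems are proved in Section \ref{S4}, and Section \ref{S5} collects comments and open questions.

\section{Preliminaries}\label{S2}

From now on, $\nu=1$ unless otherwise stated. We set $d(\xv)={\rm dist}(\xv,\Gamma)$ and fix two balls $\om_0\Subset\om_1\Subset\om$.

\subsection{The Stokes operator}

Let $\Pv$ be the orthogonal projector of $\Lv^2(\Om)$ onto $\Hv$; it is bounded in every $\Hv^k(\Om)$. Let
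\[
a(\uv,\wv)=2\int_\Om D(\uv):D(\wv)\,d\xv+\int_\Gamma M\uv\cdot\wv\,d\Gamma .
\]
Korn's inequality gives $\|\uv\|_1^2\le C(a(\uv,\uv)+\|\uv\|^2)$. The restriction of $a$ to $\Vv$ defines a nonnegative self-adjoint operator $\Av=-\Pv\Delta$ in $\Hv$ with compact resolvent. Its domain is $\{\uv\in\Vv\cap\Hv^2(\Om):\mathcal{N}(\uv)=\ov\}$, and the usual elliptic estimates $\|\uv\|_{k+2}\le C_k(\|\Av\uv\|_k+\|\uv\|)$ hold; see \cite{SS,AACG}.

Let $(\lambda_j,\ph_j)$ be the eigenpairs of $\Av$. For $\Lambda\ge1$, let $\Hv_\Lambda$ be the span of the $\ph_j$ with $\lambda_j\le\Lambda$, and let $\Pv_\Lambda$ be the orthogonal projector onto $\Hv_\Lambda$. Elliptic regularity and a min-max comparison with the Neumann Laplacian give
\begin{equation}\label{bern}
\|\uv\|_k\le C_k\Lambda^{k/2}\|\uv\|\quad\forall\,\uv\in\Hv_\Lambda,\qquad \dim\Hv_\Lambda\le C\Lambda^{3/2}.
\end{equation}

We need a spectral inequality in the spirit of \cite{LR,CSL}. Any exponent smaller than $1$ is enough for us, and this allows a proof that uses only interior estimates.

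\begin{lemma}\label{spectral}
There exists $\beta\ge1$ such that $\|\uv\|^2\le e^{\beta\Lambda^{3/4}}\|\uv\|^2_{\Lv^2(\om)}$ for all $\Lambda\ge1$ and $\uv\in\Hv_\Lambda$.
\end{lemma}

\begin{proof}
We may assume that $K=\Lambda^{1/2}$ is large and that $\uv=\sum a_j\ph_j$ has norm one. The components of
\[
\Wv(s,\xv)=\sum_j a_j\cosh(\sqrt{\lambda_j}\,s)\curl\ph_j(\xv)
\]
are harmonic in $\mathbb{R}\times\Om$ and even in $s$, and $|\Wv|\le CK^3e^{K|s|}$ by \eqref{bern}. Let $\mathcal{W}(\delta)$ be the supremum of $|\Wv|$ on the set $\{|s|\le\delta,\ d(\xv)\ge\delta\}$.

\smallskip\noindent$\bullet$ \textsc{Recovering $\uv$ from its curl.}
The operator $\curl:\Lv^2(\Om)\to\Hv^{-1}(\Om)$ has closed range \cite{CM}. Its kernel in $\Hv$ is finite-dimensional and consists of analytic fields, so $\|\cdot\|_{\Lv^2(\om_0)}$ is a norm on this kernel. Together with Hardy's inequality, this gives $\|\uv\|\le C\|d\curl\uv\|+C\|\uv\|_{\Lv^2(\om_0)}$. Since $\|\curl\uv\|\le CK$, we can fix $\delta_0<1/2$ so small that
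\begin{equation}\label{rec}
1\le\tfrac14+C\,\mathcal{W}(\delta_0/K)+C\|\uv\|_{\Lv^2(\om_0)}
\end{equation}
and that $d$ is smooth on $\{d\le3\delta_0\}$.

\smallskip\noindent$\bullet$ \textsc{Approaching the wall.}
Let $\delta_0K^{-1/2}\le\delta\le\delta_0$ and $\delta'=\delta K^{-1/2}$. We claim that, if $\mathcal{W}(\delta)\le1$,
\begin{equation}\label{step}
\mathcal{W}(\delta')\le K^Ce^{3K\delta}\,\mathcal{W}(\delta)^\theta,\qquad\theta=\tfrac18K^{-1/2}.
\end{equation}
It suffices to consider $|s|\le\delta'$ and $\delta'\le d(\xv)<\delta$. Let $\xv'$ be the point of the normal line through $\xv$ with $d(\xv')=2\delta$. Let $n(r)$ be the $L^2$ norm of $\Wv$ on the ball of center $(s,\xv')$ and radius $r\le2\delta$. Since $\Wv$ is harmonic, $\log n$ is a nondecreasing convex function of $\log r$. Hence
\[
n(2\delta-\delta'/2)\le n(\delta/2)^\theta\,n(2\delta)^{1-\theta}\le C\,\mathcal{W}(\delta)^\theta K^3e^{3K\delta}.
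\]
The ball of radius $2\delta-\delta'/2$ contains the ball of center $(s,\xv)$ and radius $\delta'/2$. The mean value property then yields \eqref{step}.

\smallskip\noindent$\bullet$ \textsc{Conclusion.}
Suppose that $\mathcal{W}(\delta_0)\le\exp(-1000K^{3/2})$. Two applications of \eqref{step} give $\mathcal{W}(\delta_0K^{-1/2})\le\exp(-62K)$ and $\mathcal{W}(\delta_0/K)\le\exp(-K^{1/2})$. Then \eqref{rec} implies $\|\uv\|_{\Lv^2(\om_0)}\ge c$.

In the opposite case, we use the interior H\"older stability of the Cauchy problem for harmonic functions \cite{LR,ARRV}. Since $\partial_s\Wv(0,\cdot)=\ov$, there exists $\theta_0\in(0,1)$, independent of $K$, such that
\[
\mathcal{W}(\delta_0)\le C\Big(\sup_{(-1,1)\times\Om}|\Wv|\Big)^{1-\theta_0}\|\Wv(0,\cdot)\|_{\Hv^1(\om_0)}^{\theta_0}.
\]
By interpolation and \eqref{bern}, $\|\Wv(0,\cdot)\|_{\Hv^1(\om_0)}\le CK^2\|\uv\|_{\Lv^2(\om_0)}^{1/2}$. Therefore $\|\uv\|_{\Lv^2(\om_0)}\ge\exp(-CK^{3/2})$.
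\end{proof}

\subsection{The Leray-$\alpha$ system and its local null controllability}

Set $J_\alpha=({\rm Id}+\alpha^2\Av)^{-1}$, so that $\zv=J_\alpha\yv$ in \eqref{LA}. By the spectral theorem,
\begin{equation}\label{J}
\|J_\alpha\uv\|\le\|\uv\|,\qquad\|J_\alpha\uv-\uv\|\le C\alpha\|\uv\|_1\quad\forall\,\uv\in\Vv.
\end{equation}
For fixed $\alpha>0$, $J_\alpha$ maps $\Hv$ continuously into $\Lv^\infty(\Om)$. Moreover, $((\zv\cdot\nabla)\uv,\uv)=0$ for $\uv\in\Vv$. The standard proof in \cite[Proposition 1]{AFS} uses only these facts. It shows that, for $\yv_0\in\Hv$ and $\vv\in\Lv^2(\om\times(0,T))$, system \eqref{LA} has a unique solution
\[
\yv\in L^2(0,T;\Vv)\cap H^1(0,T;\Vv')\subset C^0([0,T];\Hv).
\]
The same Gronwall argument gives continuous dependence on $(\yv_0,\vv)$, and
\begin{equation}\label{energy}
\frac12\frac d{dt}\|\yv\|^2+a(\yv,\yv)=(\vv1_\om,\yv).
\end{equation}

For a given $\Lambda\ge1$, we write $\yv^-=\Pv_\Lambda\yv$ and $\yv^+=\yv-\yv^-$. For $\ph\in\Hv_\Lambda$, we have $((\zv\cdot\nabla)\yv,\ph)=-((\zv\cdot\nabla)\ph,\yv)$ and $\|\nabla\ph\|_\infty\le C\|\ph\|_3$. Consequently,
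\begin{equation}\label{low}
\|\Pv_\Lambda((\zv\cdot\nabla)\yv)\|\le C_0\Lambda^{3/2}\|\yv\|^2,
\end{equation}
with $C_0$ independent of $\alpha$.

The local result follows from a nonlinear version of the iteration in \cite{LR}.

\begin{propo}\label{local}
There exists $K_0>0$ such that, if $T\in(0,1]$, $\alpha>0$ and $\|\yv_0\|\le\exp(-K_0T^{-3})$, then \eqref{LA} has a null control with $\|\vv\|_{L^\infty(\Lv^2)}\le1$.
\end{propo}

\begin{proof}
Let $\Lambda$ be large. Put $X=\beta\Lambda^{3/4}$ and $\theta=5X/\Lambda\le1/2$, and assume that $\|\yv(0)\|\le e^{-6X}$. By Lemma \ref{spectral}, the operator $G_\Lambda=\Pv_\Lambda1_\om$ is invertible on $\Hv_\Lambda$ and $\|G_\Lambda^{-1}\|\le e^X$. Take
\[
\vv(t)=-\theta^{-1}G_\Lambda^{-1}e^{-t\Av}\yv^-(0)\ \hbox{ on }(0,\theta),\qquad\vv=\ov\ \hbox{ on }(\theta,2\theta).
\]
Then $\|\vv(t)\|\le\theta^{-1}e^{-5X}\le1$, and \eqref{energy} gives $\|\yv(t)\|\le2e^{-5X}$ on $[0,2\theta]$.

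Without the nonlinear term, $\yv^-(t)$ would be equal to $\max(1-t/\theta,0)\,e^{-t\Av}\yv^-(0)$. Hence \eqref{low} gives $\|\yv^-\|\le4C_0\Lambda^{3/2}e^{-10X}$ on $[\theta,2\theta]$. On this interval, $\frac d{dt}\|\yv\|^2\le-2\Lambda(\|\yv\|^2-\|\yv^-\|^2)$. It follows that
\[
\|\yv(2\theta)\|\le2e^{-5X-\Lambda\theta}+4C_0\Lambda^{3/2}e^{-10X}\le e^{-9X}.
\]

We can therefore repeat the construction with $X$ replaced by $3X/2$, and so on. If we start from $\Lambda_0$, the total time is $C\Lambda_0^{-1/4}$ and the state tends to zero. It is enough to take $\Lambda_0=C'T^{-4}$ with $C'$ large and to extend the control by zero.
\end{proof}

\subsection{From polynomial to exponential accuracy}

\begin{propo}\label{degree}
There exists $c_0\in(0,1/2]$ such that, for every $\Lambda_1\ge\max(1,\lambda_1)$, some $\Lambda\in[\Lambda_1,2\Lambda_1]$ has the following property. Let $\eta=c_0\Lambda^{-2}$, let $\mathbb{B}$ be the closed ball of radius $\eta$ centered at $\ov$ in $\Hv_\Lambda$, and let $\Yv:\mathbb{B}\to\Hv$ be continuous, with
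\[
\|\Yv(\xiv)-\xiv\|\le\eta/3\quad\forall\,\xiv\in\mathbb{B}.
\]
Then, for all $\alpha>0$ and $S>0$, there exists $\xiv\in\mathbb{B}$ such that the solution to \eqref{LA} with $\vv=\ov$ and $\yv_0=\Yv(\xiv)$ satisfies $\|\yv(S)\|\le e^{-\Lambda S/2}$.
\end{propo}

\begin{proof}
By \eqref{bern}, $[\Lambda_1,2\Lambda_1]$ contains at most $C\Lambda_1^{3/2}$ eigenvalues. Hence it contains an interval $(\Lambda-g,\Lambda+g)$ free of eigenvalues, with $g\ge c\Lambda^{-1/2}$. Choose $c_0$ so small that $4C_0\Lambda^{3/2}\eta\le g$.

Let $\yv(t;\xiv)$ be the uncontrolled solution issued from $\Yv(\xiv)$, so that $\|\yv\|\le2\eta\le1$. Set $\Psi=\|\yv^-\|^2-\|\yv^+\|^2$. Since $((\zv\cdot\nabla)\yv,\yv^+)=-((\zv\cdot\nabla)\yv,\yv^-)$, we deduce from \eqref{low} that
\begin{align*}
\tfrac12\Psi'&\ge-(\Lambda-g)\|\yv^-\|^2+(\Lambda+g)\|\yv^+\|^2-2C_0\Lambda^{3/2}\|\yv\|^3\\
&=-\Lambda\Psi+(g-2C_0\Lambda^{3/2}\|\yv\|)\|\yv\|^2\ \ge\ -\Lambda\Psi .
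\end{align*}
Thus, $e^{2\Lambda t}\Psi$ is nondecreasing.

If $\|\xiv\|=\eta$, then $\|\yv^-(0)\|\ge2\eta/3$ and $\|\yv^+(0)\|\le\eta/3$. Therefore $\Psi>0$ and $\yv^-(t;\xiv)\ne\ov$ for all $t\ge0$. The maps $\yv^-(t;\cdot):\mathbb{B}\to\Hv_\Lambda$ consequently have the same Brouwer degree with respect to $\ov$. This degree is $1$, because $\yv^-(0;\cdot)$ is at distance at most $\eta/3$ from the identity.

It follows that $\yv^-(S;\xiv)=\ov$ for some $\xiv$. For this $\xiv$ we have $\Psi(S)\le0$, whence $\Psi\le0$ on the whole of $[0,S]$. Then $\frac d{dt}\|\yv\|^2\le-2\Lambda\|\yv^+\|^2\le-\Lambda\|\yv\|^2$ on $[0,S]$, and the result follows.
\end{proof}

\section{Approximate control at polynomial cost}\label{S3}

The aim of this section is to prove the following result.

\begin{propo}\label{steer}
There exist $C_1\ge1$ and $c_1>0$ with the following property. Let $L\ge1$, $\mu\ge1$ and $0<\tau\le(\mu e^{C_1L})^{-4}$. To each pair $\uv^0,\uv^1\in\Vv\cap\Hv^3(\Om)$ with $\|\uv^i\|_3\le\mu$ we can associate, in a continuous way, a control $\vv\in L^\infty(0,\sqrt\tau;\Lv^2(\om))$ of norm at most $\tau^{-3}$ such that
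\begin{equation}\label{approx}
\|\yv(\sqrt\tau)-\uv^1\|\le e^{C_1L}\big(\|\yv_0-\uv^0\|+\mu^2\tau^{1/4}\big)+C_1e^{-c_1L}\|\uv^1-\uv^0\|_1
\end{equation}
for all $\yv_0\in\Hv$ and $\alpha\in(0,\tau^2]$, where $\yv$ is the solution to \eqref{LA}.
\end{propo}

The general scheme is Coron's return method \cite{Coron,Glass}, combined with the boundary layer expansion of \cite{IS} and the dissipation of a prepared layer, as in \cite{Marbach,CMS}. Here the layer cannot be prepared by a control on the wall, and we use a symmetry in time instead.

In this section, $\E$ stands for any quantity of the form $e^{CL}$, with $C$ independent of $L$, $\mu$, $\tau$ and $\alpha$. The constant $C_1$ is taken larger than the finitely many constants $C$ that appear in this way. In particular, $\E\mu\tau^{1/4}\le1$.

\subsection{A steady flow that empties the domain}

\begin{lemma}\label{flow}
There exists $\Bv\in C_c^\infty(\om_0)^N$ such that the flow $\Phi_\vartheta$ of $\Uv=\Pv\Bv$ satisfies
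\[
\big|\{\xv\in\Om:\Phi_\vartheta(\xv)\notin\om_1\ \ \forall\,\vartheta\in[0,L]\}\big|\le Ce^{-cL}\quad\forall\,L\ge1.
\]
\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be the space of $\phi\in C^\infty(\overline\Om)$ with $\partial_\nv\phi=0$ and $\Delta\phi\in C_c^\infty(\om_0)$. We use the following Runge property, stated in this form in \cite[Lemma 2.2]{LLWZ}: the vectors $\nabla\phi(\xv)$, $\phi\in\mathcal{P}$, span $\mathbb{R}^N$ at each $\xv\in\Om\setminus\overline\om_0$, and the traces of the functions of $\mathcal{P}$ are dense in $C^2(\Gamma)$.

\smallskip\noindent$\bullet$ \textsc{Choice of the potential.}
The Morse functions on $\Gamma$ whose Laplacian is nonzero at every critical point form a nonempty open subset of $C^2(\Gamma)$. Take $\phi\in\mathcal{P}$ with trace in this set. At a critical point on $\Gamma$, the mixed entries of $\nabla^2\phi$ vanish because $\partial_\nv\phi=0$, and $\partial_\nv^2\phi=-\Delta_\Gamma\phi\ne0$. Hence $\nabla^2\phi$ is invertible there. Consequently, in a thin closed collar of $\Gamma$, all critical points of $\phi$ and of its small $C^2$ perturbations are nondegenerate.

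On the rest of $\overline\Om\setminus\om_1$, the gradients of finitely many functions of $\mathcal{P}$ span $\mathbb{R}^N$ at every point. By Sard's theorem, after adding a small combination of these functions, all critical points of $\phi$ in $\overline\Om\setminus\om_1$ are nondegenerate. Call them $\xv_1,\dots,\xv_n$. Since $\Delta\phi$ has zero mean, there exists $\Bv\in C_c^\infty(\om_0)^N$ with $\nabla\cdot\Bv=-\Delta\phi$. Then $\Uv=\Pv\Bv=\Bv+\nabla\phi$, and $\Phi_\vartheta$ is a volume-preserving flow on $\overline\Om$.

\smallskip\noindent$\bullet$ \textsc{Escape from a critical point.}
The matrix $\nabla^2\phi(\xv_i)$ is invertible and has zero trace, so it has a positive eigenvalue. Extend $\phi$ smoothly to $\mathbb{R}^N$ and take small disjoint balls $B_i$ centered at the $\xv_i$. Let $X$ be the difference of two trajectories that stay in $B_i\setminus\om_1$, and let $X_\pm$ be its components in the positive and negative spaces of $\nabla^2\phi(\xv_i)$. Then
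\[
(|X_+|^2-|X_-|^2)'\ge c|X|^2 .
\]
If $X_-(0)=0$ and both trajectories stay in $B_i\setminus\om_1$ during a time $\vartheta$, it follows that $|X(0)|\le Ce^{-c\vartheta/2}$. By Fubini's theorem, the set $Z_i(\vartheta)$ of points that stay there during a time $\vartheta$ has measure at most $Ce^{-c\vartheta/2}$.

\smallskip\noindent$\bullet$ \textsc{Conclusion.}
Along a trajectory that avoids $\om_1$, $\phi$ increases at the rate $|\nabla\phi|^2$. Such a trajectory therefore spends a time at most $C'$ outside the half-size balls $\frac12B_i$. Crossing a shell $B_i\setminus\frac12B_i$ takes a time at least $c'$. Fix an integer $n'>C'/c'$ and divide $[0,L]$ into $n'$ equal intervals, where we may assume $L>n'c'$. During one of them, the trajectory stays in a single $B_i$. The set in the statement is thus contained in the union of the $\Phi_{-jL/n'}(Z_i(L/n'))$, with $0\le j<n'$ and $1\le i\le n$. Since volume is preserved, the lemma follows.
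\end{proof}

For a vector field $\Fv$, we set
\[
((\nabla\Uv)^T\Fv)_i=\sum_jF_j\partial_iU_j,\qquad \mathcal{L}\Fv=(\Uv\cdot\nabla)\Fv+(\nabla\Uv)^T\Fv,\qquad R\Fv=(\Fv\cdot\nabla)\Uv-(\nabla\Uv)^T\Fv .
\]
Since $\Uv$ is a harmonic gradient outside $\om_0$, both $R\Fv$ and $\Delta\Uv$ are supported in $\om_0$. The operator $\mathcal{L}$ maps gradients to gradients. Hence, for every $\ev\in\Hv$,
\begin{equation}\label{lie}
((\Uv\cdot\nabla)\Pv\Fv+(\Pv\Fv\cdot\nabla)\Uv,\ev)=(\mathcal{L}\Fv+R\Pv\Fv,\ev),\qquad((\Uv\cdot\nabla)\Uv,\ev)=(R\Uv,\ev).
\end{equation}

\subsection{The speed of the flow and the boundary layer}

Fix $\delta>0$ such that $d$ is smooth on $\{d\le2\delta\}$. On $\{d\le\delta\}$, define the smooth function $\kappa=(\Uv\cdot\nabla d)/d$ and the matrix $\mathcal{B}$ given by
\[
\mathcal{B}\Fv=({\rm Id}-\nabla d\otimes\nabla d)(\nabla\Uv)^T\Fv+\big(\Fv\cdot(\Uv\cdot\nabla)\nabla d\big)\nabla d .
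\]
We extend both smoothly to $\overline\Om$.

Since $|\Uv\cdot\nabla d|\le Cd$, there is a cut-off function $\zeta$, with $0\le\zeta\le1$, $\zeta=1$ near $\Gamma$ and $\|\zeta\|_{C^2}\le\E$, such that $\Phi_\vartheta({\rm supp}\,\zeta)\subset\{d<\delta\}$ for $|\vartheta|\le L$. Extend $\mathcal{N}(\Uv)$ by taking it constant along the normals, and put $\sv=\zeta\,\mathcal{N}(\Uv)$. Then $\sv\cdot\nabla d=0$. For $|\vartheta|\le L$, set
\[
k(\vartheta,\xv)=\exp\Big(-\int_0^\vartheta\kappa(\Phi_{\vartheta'}\xv)\,d\vartheta'\Big),\qquad\Sv(\vartheta,\xv)=k(\vartheta,\xv)\,\mathcal{R}(\vartheta,\xv)\,\sv(\Phi_\vartheta\xv),
\]
where $\partial_\vartheta\mathcal{R}=\mathcal{R}\,\mathcal{B}(\Phi_\vartheta\xv)$ and $\mathcal{R}(0,\xv)={\rm Id}$. There exists $C_*\ge1$, independent of $L$, such that
\begin{equation}\label{kS}
k^{\pm2}\le e^{C_*|\vartheta|},\qquad|\Sv|\le Ce^{C_*|\vartheta|}.
\end{equation}
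The derivatives in $\xv$ of $k$ and $\Sv$ up to order two are bounded by $\E$.

We now choose the speed. Fix $\psi\in C^\infty(\mathbb{R})$ with $0\le\psi'\le1$, $\psi=0$ on $(-\infty,1]$ and $\psi'=1$ on $[2,\infty)$. Set
\[
\jp{s}=(s^2+s_0^2)^{1/2},\qquad\Theta(s)=\frac1{10\,C_*}\,\psi(-\log\jp{s}),
\]
where $s_0$ is determined by $\Theta(0)=L$. Then $s_0^{-1}\le\E$. The function $\Theta$ is even, vanishes for $|s|\ge1/2$ and is nondecreasing for $s\le0$. Moreover, $|\Theta'|\le1/\jp{s}$, $|\Theta''|\le\E$ and
\begin{equation}\label{slow}
e^{C_*|\Theta(r)-\Theta(s)|}\le\varpi(s,r):=\max\Big(\frac{\jp{s}}{\jp{r}},\frac{\jp{r}}{\jp{s}}\Big)^{1/10}.
\end{equation}

The reference velocity will be $\Theta'(s)\Uv$, whose flow is $\Phi_{\Theta(s)}$. It does not satisfy the Navier condition. The defect is corrected by a profile $\bv(s,\xv,Z)$, $Z\ge0$, which vanishes for $s\le-1$ and solves
\begin{equation}\label{layer}
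\partial_s\bv+\Theta'\big[(\Uv\cdot\nabla_\xv)\bv+\mathcal{B}\bv+\kappa Z\partial_Z\bv\big]=\partial_Z^2\bv,\qquad\partial_Z\bv|_{Z=0}=\Theta'\sv .
\end{equation}

\begin{lemma}\label{BL}
Problem \eqref{layer} has a smooth solution, supported in $\{d<\delta\}$, such that $\bv\cdot\nabla d=0$. For $s\ge-1$, $0\le i\le2$ and $0\le j\le1$, it satisfies
\begin{equation}\label{crude}
|\nabla_\xv^i\partial_Z^j\bv|\le\E\,(2+s)^{-(3+j)/2}\Big(1+\frac Z{\sqrt{2+s}}\Big)^{-2}.
\end{equation}
Furthermore,
\begin{equation}\label{sharp}
\int_{-1}^\infty\sup_{\xv,Z}|\partial_Z\bv(s,\xv,Z)|\,ds\le CL .
\end{equation}
\end{lemma}

The point of \eqref{sharp} is that its right-hand side is $CL$ and not $\E$.

\medskip
\begin{proof}
$\bullet$ \textsc{A formula for $\bv$.}
Follow a trajectory of $\Theta'\Uv$. Remove $\mathcal{B}$ by variation of constants, remove $\kappa Z\partial_Z$ by rescaling $Z$, and change the time variable. Then \eqref{layer} becomes the heat equation on a half-line with smooth Neumann data. It has a smooth solution, given in terms of $G(t,Z)=(4\pi t)^{-1/2}e^{-Z^2/4t}$ by
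\begin{equation}\label{formula}
\bv(s,\xv,Z)=-2\int_{-\infty}^sG(\TT,Z)\,\Sv(\Theta(r)-\Theta(s),\xv)\,\Theta'(r)\,dr,
\end{equation}
where
\[
\TT=\TT(s,r,\xv)=\int_r^sk(\Theta(r')-\Theta(s),\xv)^2\,dr' .
\]
The support property follows from the choice of $\zeta$. By the definition of $\mathcal{B}$, the function $\bv\cdot\nabla d$ solves the scalar version of \eqref{layer}, without $\mathcal{B}$ and with zero data. Hence it vanishes. We will use that
\[
\Sv(\Theta(r)-\Theta(s),\xv)\,\Theta'(r)=\partial_r\mathcal{A},\qquad\mathcal{A}=\int_0^{\Theta(r)-\Theta(s)}\Sv(\vartheta,\xv)\,d\vartheta .
\]

\smallskip\noindent$\bullet$ \textsc{Proof of \eqref{crude}.}
For $i\le2$, we have $|\nabla_\xv^i\TT|\le\E\TT$. Also, $\E^{-1}\le|\partial_r\TT|\le\E$ and $|\Theta'|\le\E$. Let $s\le1$. Differentiating \eqref{formula} and taking $\TT$ as the variable of integration, we get
\[
|\nabla_\xv^i\partial_Z^j\bv|\le\E\int_0^{\E}(Z/\TT)^j\,\TT^{-1/2}e^{-Z^2/8\TT}\,d\TT\le\E(1+Z)^{-2}.
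\]
Now let $s\ge1$. The flow has returned to its starting point, so $\mathcal{A}=\ov$ for $|r|\ge1/2$. An integration by parts gives
\[
\bv=2\int_{-1/2}^{1/2}(\partial_tG)(\TT,Z)\,\partial_r\TT\,\mathcal{A}\,dr,\qquad\hbox{with } s/2\le\TT\le\E s .
\]
The estimate \eqref{crude} follows from the Gaussian bounds for the derivatives of $\partial_tG$.

\smallskip\noindent$\bullet$ \textsc{Proof of \eqref{sharp}.}
We claim that
\begin{equation}\label{claim}
|\partial_Z\bv(s,\xv,Z)|\le C/\jp{s}.
\end{equation}
By \eqref{kS} and \eqref{slow}, we have $|\Sv|+|\mathcal{A}|\le C\varpi$ and $\varpi^{-1}\le|\partial_r\TT|\le\varpi$, where $\varpi=\varpi(s,r)$. Split the integral in \eqref{formula} at $r_1=s-\jp{s}/2$.

On $(r_1,s)$, $\jp{r}$ is comparable to $\jp{s}$, so $\varpi\le C$ and $|\Theta'(r)|\le C/\jp{s}$. Since $\int_0^\infty|\partial_ZG(t,Z)|\,dt=1/2$ for $Z>0$, this part contributes at most $C/\jp{s}$.

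Let $r\le r_1$. For $r'\in(r,s)$ we have $\jp{r'}\le3(s-r)$. On at least half of this interval, we also have $\jp{r'}\ge(s-r)/4\ge\jp{s}/8$. Therefore
\[
\TT\ge c\,(s-r)^{9/10}\jp{s}^{1/10}.
\]
We integrate by parts on $(-\infty,r_1)$ and use $|\partial_ZG|\le C/t$ and $|\partial_t\partial_ZG|\le C/t^2$. The boundary term at $r_1$ is at most $C/\jp{s}$. With $r=\jp{s}\tilde r$ and $\tilde s=s/\jp{s}\in[-1,1]$, the remaining integral is bounded by
\[
C\int_{-\infty}^{r_1}\frac{\varpi^2}{\TT^2}\,dr\le\frac C{\jp{s}}\int_{-\infty}^{\tilde s-1/2}\frac{|\tilde r|^{-1/5}+(1+|\tilde r|)^{1/5}}{(\tilde s-\tilde r)^{9/5}}\,d\tilde r\le\frac C{\jp{s}}.
\]
This proves \eqref{claim}. Finally, \eqref{crude} and \eqref{claim} bound the left-hand side of \eqref{sharp} by
\[
C\int_{-1}^{\E}\frac{ds}{\jp{s}}+\E\int_{\E}^\infty\frac{ds}{s^2}\le CL,
\]
since $s_0^{-1}\le\E$.
\end{proof}

\subsection{Proof of Proposition \ref{steer}}

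$\bullet$ \textsc{The transported field.}
We transport the data as differential one-forms, as in \cite{HLZ,LLWZ}. Fix a nonnegative $\chi\in C_c^\infty(\om)$ with $\chi=1$ near $\overline\om_1$, and set
\[
I(\xv)=\int_0^L\chi(\Phi_\vartheta\xv)\,d\vartheta .
\]
There exists $c_2>0$ such that $I\ge c_2$ whenever the trajectory meets $\om_1$ during $[0,L]$. Hence $|\{I<c_2\}|\le Ce^{-cL}$ by Lemma \ref{flow}. Fix a smooth function $f$ on $[0,\infty)$ with $0\le If(I)\le1$ and $f(I)=1/I$ for $I\ge c_2$.

With the notation $\Phi^*\Wv=(D\Phi)^T(\Wv\circ\Phi)$, define $\Wv(s,\xv)$ by
\[
\Phi_{\Theta(s)}^*\Wv(s)=\uv^0+(\uv^1-\uv^0)f(I)\int_0^{\Theta(\min(s,0))}\chi\circ\Phi_\vartheta\,d\vartheta .
\]
Differentiating in $s$, we find that $\gv:=\partial_s\Wv+\Theta'\mathcal{L}\Wv$ is supported in ${\rm supp}\,\chi$. Let $\wv=\Pv\Wv$. Then $\|\wv\|_3+\|\gv\|\le\E\mu$ and $\wv(-1)=\uv^0$. For $s\ge1$,
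\begin{equation}\label{target}
\|\wv(s)-\uv^1\|\le\|\uv^1-\uv^0\|_{\Lv^4}\,|\{I<c_2\}|^{1/4}\le Ce^{-c_1L}\|\uv^1-\uv^0\|_1 .
\end{equation}

\smallskip\noindent$\bullet$ \textsc{The approximate solution and the control.}
For $0\le t\le\sqrt\tau$, all functions of $s$ are evaluated at $s=t/\tau-1$. For a profile $F(s,\xv,Z)$, we write $\{F\}$ for its value at $Z=d(\xv)/\sqrt\tau$. Set
\[
\bv_\tau=\tau^{-1/2}\{\bv\},\qquad\ell=(\tau+t)^{1/2},\qquad h=\tau/\ell^2\le1 .
\]
Then \eqref{crude} reads
\begin{equation}\label{size}
\tau^{-(1+j)/2}\,|\{\nabla_\xv^i\partial_Z^j\bv\}|\le\E\,h\,\ell^{-1-j}(1+d/\ell)^{-2},
\end{equation}
and the last factor has $L^p(\Om)$ norm at most $C\ell^{1/p}$. We also note that
\begin{equation}\label{ints}
\int_0^{\sqrt\tau}h\ell^{-3/2}\,dt\le C\tau^{1/4},\qquad\int_0^{\sqrt\tau}(1+h^2\ell^{-1})\,dt\le C\tau^{1/2}.
\end{equation}

Since $\bv\cdot\nabla d=0$, the field $\bv_\tau$ is tangent to $\Gamma$ and $\nabla\cdot\bv_\tau=\tau^{-1/2}\{\nabla_\xv\cdot\bv\}$. Thus $\Pv\bv_\tau=\bv_\tau-\nabla q$, with $\Delta q=\nabla\cdot\bv_\tau$ and $\partial_\nv q=0$. The $H^2$, $W^{2,4}$ and $C^{2,1/2}$ estimates for this Neumann problem give
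\begin{equation}\label{q}
\|\nabla q\|_1\le\E h\ell^{-1/2},\qquad\|\nabla q\|_\infty\le\E h\ell^{-3/4},\qquad\|\nabla^2q\|_\infty\le\E h\ell^{-3/2}.
\end{equation}

We define
\begin{align*}
\uv&=\tau^{-1}\Theta'\Uv+\wv+\Pv\bv_\tau,\\
\vv&=\tau^{-2}\big(\Theta''\Bv+(\Theta')^2R\Uv\big)+\tau^{-1}\big(\gv-\Theta'\Delta\Uv+\Theta'R(\wv+\Pv\bv_\tau)\big).
\end{align*}
The control $\vv$ is supported in $\om$, is a continuous affine function of $(\uv^0,\uv^1)$ and satisfies $\|\vv(t)\|\le\E\tau^{-2}\le\tau^{-3}$. The field $\uv$ takes values in $\Vv$, with $\uv(0)=\uv^0$ and $\|\uv\|_1\le\E\tau^{-1}$. Moreover,
\[
\|\nabla\uv\|_\infty\le C\tau^{-1}\Big(|\Theta'|+\sup_{\xv,Z}|\partial_Z\bv|\Big)+\E(\mu+h\ell^{-3/2}).
\]
From $\int|\Theta'|\,ds=2L$, \eqref{sharp} and \eqref{ints}, we obtain the key bound
\begin{equation}\label{action}
\int_0^{\sqrt\tau}\|\nabla\uv\|_\infty\,dt\le CL+\E\mu\tau^{1/4}\le CL .
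\end{equation}

\smallskip\noindent$\bullet$ \textsc{The residual.}
For $\ev\in\Vv$, let
\[
\mathcal{F}(\ev)=(\uv_t,\ev)+a(\uv,\ev)+((\uv\cdot\nabla)\uv,\ev)-(\vv,\ev).
\]
We claim that
\begin{equation}\label{res}
|\mathcal{F}(\ev)|\le\E\mu^2\big[(1+h\ell^{-1/2})\|\ev\|_1+h\ell^{-3/2}\|\ev\|\big].
\end{equation}
Put $\cv=\wv-\nabla q$, so that $\wv+\Pv\bv_\tau=\bv_\tau+\cv$. We use \eqref{lie} and the identity $a(\Uv,\ev)=-(\Delta\Uv,\ev)+\int_\Gamma\sv\cdot\ev$. The terms supported in $\om$ cancel with $\vv$, and we are left with
\begin{equation}\label{split}
\begin{split}
\mathcal{F}(\ev)={}&(\partial_t\bv_\tau+\tau^{-1}\Theta'\mathcal{L}\bv_\tau,\ev)+a(\bv_\tau,\ev)+\tau^{-1}\Theta'\int_\Gamma\sv\cdot\ev\,d\Gamma\\
&+a(\cv,\ev)+\big(((\bv_\tau+\cv)\cdot\nabla)(\bv_\tau+\cv),\ev\big).
\end{split}
\end{equation}

Consider the first term. The vector $(\nabla\Uv)^T\bv-\mathcal{B}\bv$ is parallel to $\nabla d$; write it as $b_*\nabla d$. By \eqref{layer},
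\[
\partial_t\bv_\tau+\tau^{-1}\Theta'\mathcal{L}\bv_\tau=\tau^{-3/2}\{\partial_Z^2\bv\}+\tau^{-3/2}\Theta'\{b_*\}\nabla d .
\]
If $\bar b_*=-\int_Z^\infty b_*$, then $\{b_*\}\nabla d=\sqrt\tau\,(\nabla\{\bar b_*\}-\{\nabla_\xv\bar b_*\})$. The gradient is orthogonal to $\ev$. Hence the normal part contributes at most $\E\tau^{-3/4}\|\ev\|$, and only when $t\le2\tau$. This is bounded by $\E h\ell^{-3/2}\|\ev\|$.

Next, let $\Fv=\tau^{-1}\{\partial_Z\bv\}$. By \eqref{size}, $\nabla\bv_\tau$ is equal to $\Fv\otimes\nabla d$ up to a term of $L^2$ norm at most $\E h\ell^{-1/2}$. We have $\Fv\cdot\nabla d=0$, while $\Fv=\tau^{-1}\Theta'\sv$ and $\nabla d=-\nv$ on $\Gamma$. Integrating by parts, we get
\begin{align*}
\int_\Om\Fv\cdot(\nabla d\cdot\nabla)\ev&=-\tau^{-3/2}(\{\partial_Z^2\bv\},\ev)-\tau^{-1}\Theta'\int_\Gamma\sv\cdot\ev\,d\Gamma+O(\E h\ell^{-3/2}\|\ev\|),\\
\int_\Om\nabla d\cdot(\Fv\cdot\nabla)\ev&=O(\E h\ell^{-3/2}\|\ev\|).
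\end{align*}
In the second line we have used that $\nabla\cdot\Fv=\tau^{-1}\{\nabla_\xv\cdot\partial_Z\bv\}$. By the trace inequality,
\[
\Big|\int_\Gamma M\bv_\tau\cdot\ev\,d\Gamma\Big|\le\E h\ell^{-1}\big(\ell^{1/2}\|\ev\|_1+\ell^{-1/2}\|\ev\|\big).
\]
The leading terms in the first line of \eqref{split} therefore cancel, and this line satisfies \eqref{res}.

It remains to treat the second line. By \eqref{q}, $\|\cv\|_1\le\E(\mu+h\ell^{-1/2})$ and $\|\cv\|_\infty\le\E(\mu+h\ell^{-3/4})$. This takes care of $a(\cv,\ev)$. Since $\bv_\tau\cdot\nabla d=0$, the product $(\bv_\tau\cdot\nabla)\bv_\tau$ contains no derivative in $Z$, and its norm is at most $\E h^2\ell^{-3/2}$. Since $\cv\cdot\nabla d$ vanishes on $\Gamma$, Hardy's inequality and the bound $\|d\,\Fv\|_\infty\le\E h\ell^{-1}$ give
\[
\|(\cv\cdot\nabla)\bv_\tau\|+\|(\bv_\tau\cdot\nabla)\cv\|\le\E h\ell^{-1}\|\cv\|_1 .
\]
Finally, $\|(\cv\cdot\nabla)\cv\|\le C\|\cv\|_\infty\|\cv\|_1$. Each of these four terms is at most $\E\mu^2(1+h\ell^{-3/2})$, and \eqref{res} is proved.

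\smallskip\noindent$\bullet$ \textsc{The error.}
Let $\yv$ solve \eqref{LA} with the control $\vv$, and let $\ev=\yv-\uv$. Since $((\zv\cdot\nabla)\ev,\ev)=0$,
\[
\frac12\frac d{dt}\|\ev\|^2+a(\ev,\ev)=-\mathcal{F}(\ev)-\big(((\zv-\uv)\cdot\nabla)\uv,\ev\big).
\]
By \eqref{J} and $\alpha\le\tau^2$, we have $\|\zv-\uv\|\le\|\ev\|+\E\tau$. Using \eqref{res} and the inequalities of Korn and Young, we find
\[
\frac d{dt}\|\ev\|^2\le C\gamma(t)\big(\|\ev\|^2+\E\mu^4\tau^{1/2}\big)+\E\mu^4(1+h^2\ell^{-1}),\qquad\gamma=1+\|\nabla\uv\|_\infty+\tau^{-1/4}h\ell^{-3/2}.
\]
By \eqref{ints} and \eqref{action}, $\int_0^{\sqrt\tau}\gamma\,dt\le CL$. Gronwall's Lemma then gives
\[
\|\ev(\sqrt\tau)\|\le\E\big(\|\yv_0-\uv^0\|+\mu^2\tau^{1/4}\big).
\]
At $t=\sqrt\tau$ we have $s\ge1$, $\Theta'=0$ and $\|\Pv\bv_\tau\|\le\E h\ell^{-1/2}\le\E\tau^{3/8}$. In view of \eqref{target}, this proves \eqref{approx}. \hfill$\Box$

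\section{The null controls: Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{S4}

\begin{proof}[Proof of Theorem \ref{T1}]
Since $\rho\ge2$, every constant is bounded by a fixed power of $\rho$. The control is built in four stages, each of length at most $T/4$.

Apply Proposition \ref{degree} with $\Lambda_1=K_1T^{-4}$, where $K_1=\max(512K_0,\lambda_1,1)$. This furnishes $\Lambda$ and a ball $\mathbb{B}$ of radius $\eta\ge\rho^{-C}$. By \eqref{bern}, $\|\xiv\|_3\le C$ for all $\xiv\in\mathbb{B}$.

\smallskip\noindent$\bullet$ \textsc{Regularization.}
We first take $\vv=\ov$. By \eqref{energy}, there exists $t_0\in[0,T/4]$ such that $a(\yv(t_0),\yv(t_0))\le2\|\yv_0\|^2/T\le2\rho^2$. For $\Lambda'\ge1$, the field $\uv^0=\Pv_{\Lambda'}\yv(t_0)$ satisfies
\[
\|\uv^0\|_1\le C\rho,\qquad\|\yv(t_0)-\uv^0\|\le C\rho\,(\Lambda')^{-1/2},\qquad\|\uv^0\|_3\le C\rho\,(\Lambda')^{3/2}.
\]

\smallskip\noindent$\bullet$ \textsc{Approximate control.}
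We apply Proposition \ref{steer} from time $t_0$, with this $\uv^0$ and with $\uv^1=\xiv\in\mathbb{B}$. The parameters are chosen in the following order:
\begin{enumerate}
\item $L=C\log\rho$, so that $C_1e^{-c_1L}\|\xiv-\uv^0\|_1\le\eta/9$. This does not depend on $\Lambda'$.
\item $\Lambda'=\rho^C$, so that $e^{C_1L}\|\yv(t_0)-\uv^0\|\le\eta/9$.
\item $\mu=\rho^C$, so that $\|\uv^0\|_3\le\mu$ and $\|\xiv\|_3\le\mu$.
\item $\tau=\rho^{-C}$, so that $e^{C_1L}\mu^2\tau^{1/4}\le\eta/9$ and $\sqrt\tau\le T/4$. In particular, $\tau\le(\mu e^{C_1L})^{-4}$.
\end{enumerate}
The successive constants $C$ depend only on $\Om$, $\om$ and $M$. Define $m$ by $\tau^{-3}=\rho^m$. If $\alpha\le\rho^{-m}$, then $\alpha\le\tau^2$. The state $\Yv(\xiv)$ reached at time $t_0+\sqrt\tau$ therefore satisfies $\|\Yv(\xiv)-\xiv\|\le\eta/3$, and it depends continuously on $\xiv$.

\smallskip\noindent$\bullet$ \textsc{Free decay.}
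We select the $\xiv$ given by Proposition \ref{degree} for $S=T/4$, and we take $\vv=\ov$ during a time $T/4$. The resulting state has norm at most
\[
e^{-\Lambda T/8}\le\exp\big(-K_0(T/4)^{-3}\big).
\]

\smallskip\noindent$\bullet$ \textsc{Exact control.}
Proposition \ref{local} drives this state to zero in time $T/4$, with a control of norm at most $1$. We take $\vv=\ov$ afterwards. The complete control satisfies \eqref{costa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Assume first that $\nu=1$. By \eqref{costa} and \eqref{energy}, the states $\yv_\alpha$ are bounded in $L^\infty(0,T;\Hv)\cap L^2(0,T;\Vv)$. The same is true for $\zv_\alpha=J_\alpha\yv_\alpha$. Hence $(\yv_\alpha)_t$ is bounded in $L^{4/3}(0,T;\Vv')$.

Along a subsequence, $\vv_\alpha\to\vv$ weakly-$*$ in $L^\infty(0,T;\Lv^2(\om))$ and $\yv_\alpha\to\yv$ strongly in $\Lv^2(Q)$ and weakly in $L^2(0,T;\Vv)$. Moreover, $\yv_\alpha(t)\to\yv(t)$ weakly in $\Hv$ for every $t$. By \eqref{J}, $\zv_\alpha\to\yv$ strongly in $\Lv^2(Q)$. We can thus pass to the limit in the equation and, by lower semicontinuity, in \eqref{energy}. The limit is a Leray-Hopf solution with $\yv(T)=\ov$, and $\|\vv\|_{L^\infty(\Lv^2)}\le\rho^m$.

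For general $\nu$, let $(\tilde\yv,\tilde\vv)$ be the pair just obtained for the datum $\yv_0/\nu$ and the time $\nu T$. Then $\yv(t)=\nu\tilde\yv(\nu t)$ and $\vv(t)=\nu^2\tilde\vv(\nu t)$ satisfy \eqref{NS}, \eqref{null} and \eqref{cost}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $\Psi_0$, smooth and compactly supported in $\Om\setminus\overline\om$, such that $(\yv_0,\curl\Psi_0)\ne0$. When $N=2$, $\Psi_0$ is scalar and $\curl\Psi_0$ is its rotated gradient. For both systems, the energy inequality gives
\[
Y:=\sup_t\|\yv(t)\|\le\|\yv_0\|+T\|\vv\|_{L^\infty(\Lv^2)}.
\]

a) Take $\chi_0\in C_c^\infty(\Om\setminus\overline\om)$ equal to $1$ near ${\rm supp}\,\Psi_0$. Set $\ph(t)=\curl(\chi_0\,e^{(T-t)\Delta}\Psi_0)$, where $e^{t\Delta}$ is the heat semigroup of $\mathbb{R}^N$. The field $\ph_t+\Delta\ph$ involves $e^{(T-t)\Delta}\Psi_0$ only on ${\rm supp}\,\nabla\chi_0$, so its norm is at most $Ce^{-c/T}$. Testing the Stokes system with $\ph$ and using \eqref{null}, we get
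\[
|(\yv_0,\ph(0))|\le Ce^{-c/T}Y .
\]
As $T\to0$, the left-hand side tends to $|(\yv_0,\curl\Psi_0)|>0$. This proves a), with a smaller $c$.

b) Testing \eqref{NS} with $\curl\Psi_0$, we get $|(\yv_0,\curl\Psi_0)|\le CT(Y+Y^2)$. Hence $Y\ge cT^{-1/2}$ for small $T$, and b) follows.
\end{proof}

\section{Additional comments and questions}\label{S5}

\subsection{Boundary controls}

Let $\Gamma_0$ be any nonempty open subset of $\Gamma$. As in \cite{AFS,CMS}, enlarge $\Om$ across $\Gamma_0$ to a smooth domain $\widetilde\Om$ and take $\om\Subset\widetilde\Om\setminus\overline\Om$. Extend $M$ to $\partial\widetilde\Om$ and extend $\yv_0\in\Hv$ by zero.

Apply Theorem \ref{T2} in $\widetilde\Om$ and restrict the solution to $\Om$. We obtain a weak solution with no body force that satisfies the Navier conditions on $\Gamma\setminus\Gamma_0$ and vanishes at time $T$. By the energy inequality, its trace on $\Gamma_0$ is bounded in $L^2(0,T;\Hv^{1/2})$ by a power of $(2+\|\yv_0\|)/(\nu T)$. In contrast with \cite{CMS}, $\Gamma_0$ need not meet every component of $\Gamma$. On the other hand, \cite{CMS} allows general matrices $M$ and nonzero target trajectories.

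\subsection{The no-slip condition}

We have not proved \eqref{cost} for Dirichlet conditions. Lemma \ref{spectral} and Propositions \ref{local} and \ref{degree} hold, with the same proofs, for the Dirichlet Stokes operator. It would therefore suffice to prove that approximate control to accuracy $\varepsilon$ in time $\varepsilon$ costs a power of $1/\varepsilon$, with controls depending continuously on the target.

Our construction does not give this. With no-slip walls, the boundary layer is larger by a factor $\tau^{-1/2}$, and \eqref{action} is lost. For the same reason, our exponent $m$ grows with the friction $M$. Whether the controls of \cite{HLZ,LLWZ} can be replaced by controls of subexponential size is an open question.

\subsection{Other questions}

We have made no attempt to optimize $m$, and there is a large gap between Theorem \ref{T2} and Theorem \ref{T3}\,b). It would also be interesting to remove the restriction $\alpha\le\rho^{-m}$ in Theorem \ref{T1}, and to obtain polynomial bounds for exact controllability to nonzero trajectories. For the latter problem, the spectral gap in Proposition \ref{degree} is too small to absorb the linearized transport terms, so a different invariant cone would be needed.

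\begin{thebibliography}{99}

\bibitem{AACG} P.~Acevedo Tapia, C.~Amrouche, C.~Conca, A.~Ghosh, \emph{Stokes and Navier-Stokes equations with Navier boundary conditions}, J. Differential Equations 285 (2021).

\bibitem{AS} A.~Agrachev, A.~Sarychev, \emph{Controllability of 2D Euler and Navier-Stokes equations by degenerate forcing}, Comm. Math. Phys. 265 (2006).

\bibitem{ARRV} G.~Alessandrini, L.~Rondi, E.~Rosset, S.~Vessella, \emph{The stability for the Cauchy problem for elliptic equations}, Inverse Problems 25 (2009).

\bibitem{AFS} F.~D.~Araruna, E.~Fern\'andez-Cara, D.~A.~Souza, \emph{Uniform local null control of the Leray-$\alpha$ model}, ESAIM Control Optim. Calc. Var. 20 (2014); arXiv:2402.06307.

\bibitem{BP} J.~A.~B\'arcena-Petisco, \emph{Uniform controllability of a Stokes problem with a transport term in the zero-diffusion limit}, SIAM J. Control Optim. 58 (2020).

\bibitem{CSL} F.~W.~Chaves-Silva, G.~Lebeau, \emph{Spectral inequality and optimal cost of controllability for the Stokes system}, ESAIM Control Optim. Calc. Var. 22 (2016).

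\bibitem{Coron} J.-M.~Coron, \emph{On the controllability of the 2-D incompressible Navier-Stokes equations with the Navier slip boundary conditions}, ESAIM Control Optim. Calc. Var. 1 (1996).

\bibitem{CF} J.-M.~Coron, A.~V.~Fursikov, \emph{Global exact controllability of the 2D Navier-Stokes equations on a manifold without boundary}, Russian J. Math. Phys. 4 (1996).

\bibitem{CG} J.-M.~Coron, S.~Guerrero, \emph{Singular optimal control: a linear 1-D parabolic-hyperbolic example}, Asymptot. Anal. 44 (2005).

\bibitem{CMS} J.-M.~Coron, F.~Marbach, F.~Sueur, \emph{Small-time global exact controllability of the Navier-Stokes equation with Navier slip-with-friction boundary conditions}, J. Eur. Math. Soc. 22 (2020).

\bibitem{CM} M.~Costabel, A.~McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010).

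\bibitem{FST} C.~Foias, G.~R.~Sell, R.~Temam, \emph{Inertial manifolds for nonlinear evolutionary equations}, J. Differential Equations 73 (1988).

\bibitem{Glass} O.~Glass, \emph{Exact boundary controllability of 3-D Euler equation}, ESAIM Control Optim. Calc. Var. 5 (2000).

\bibitem{GG} O.~Glass, S.~Guerrero, \emph{On the uniform controllability of the Burgers equation}, SIAM J. Control Optim. 46 (2007).

\bibitem{Guerrero} S.~Guerrero, \emph{Local exact controllability to the trajectories of the Navier-Stokes system with nonlinear Navier-slip boundary conditions}, ESAIM Control Optim. Calc. Var. 12 (2006).

\bibitem{HLZ} F.~Huang, Z.~Liu, Y.~Zhuo, \emph{Global controllability of the Navier-Stokes equations with no-slip walls}, arXiv:2612.21185.

\bibitem{IS} D.~Iftimie, F.~Sueur, \emph{Viscous boundary layers for the Navier-Stokes equations with the Navier slip conditions}, Arch. Ration. Mech. Anal. 199 (2011).

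\bibitem{LR} G.~Lebeau, L.~Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995).

\bibitem{LLWZ} J.~Liao, Q.~L\"u, Y.~Wang, P.~Zhang, \emph{Small time global controllability of Navier-Stokes equations}, arXiv:2612.24492.

\bibitem{LSZ} J.~Liao, F.~Sueur, P.~Zhang, \emph{Smooth controllability of the Navier-Stokes equation with Navier conditions. Application to Lagrangian controllability}, arXiv:2004.04358.

\bibitem{Lions} J.-L.~Lions, \emph{Are there connections between turbulence and controllability?}, 9th INRIA International Conference, Antibes, 1990.

\bibitem{Marbach} F.~Marbach, \emph{Small time global null controllability for a viscous Burgers' equation despite the presence of a boundary layer}, J. Math. Pures Appl. 102 (2014).

\bibitem{Shi} A.~Shirikyan, \emph{Exact controllability in projections for three-dimensional Navier-Stokes equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007).

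\bibitem{SS} V.~A.~Solonnikov, V.~E.~\v{S}\v{c}adilov, \emph{On a boundary value problem for a stationary system of Navier-Stokes equations}, Proc. Steklov Inst. Math. 125 (1973).

\end{thebibliography}

\end{document}
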